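\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Low degree multisections of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conic bundle over $\PP^2_\CC$ is unirational exactly when it has a rational multisection, and Iskovskikh conjectured that there is none if the discriminant is sufficiently general of large degree $d$. Diller, Ji, and Riedl recently excluded rational multisections of degree $2$. We settle the problem in every bounded degree: if the discriminant is very general, then all multisections of degree at most $\sqrt d/21$ are of general type. This comes from a Lefschetz theorem in which the curve is chosen before the cover. Namely, a very general plane curve of degree $d$ stays irreducible, with surjective map on fundamental groups, in every cover of the plane of degree at most $\sqrt d/21$ that is not of general type, whatever its branch curve. As a further application, no such cover splits a non-zero Brauer class ramified only along the curve.
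\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X\to\PP^2$ be a {\it standard conic bundle} over $\CC$, i.e., a flat morphism of relative Picard number $1$ from a smooth projective threefold, whose fibers are conics. Its {\it discriminant} is the plane curve $D$ over which the fibers are singular. A {\it multisection of degree $N$} is an irreducible surface of $X$ that maps onto $\PP^2$ with degree $N$. Birational properties of a multisection always refer to a smooth projective model.

The threefold $X$ is rationally connected. By a criterion of Enriques \cite[Proposition 10.1.1]{IP99}, it is unirational if and only if it has a rational multisection, and this is the case if $\deg D\le 8$ \cite{KM17}. {\it Iskovskikh's conjecture} predicts that there is no rational multisection if $D$ is sufficiently general of large degree (see \cite[\S1]{DJR26}); $X$ would then be rationally connected but not unirational.

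Multisections of odd degree do not exist if $D\neq\emptyset$, as the generic fiber is then a conic without rational points. Even degrees are much harder. Koll\'ar excluded double sections whose branch curve has small degree compared to $D$ \cite[Lemma 19]{Kol17}. However, rational surfaces of a given degree over the plane form an unbounded family, with branch curves of arbitrarily large degree. This difficulty was overcome in degree $2$ by Diller, Ji, and Riedl: if $D$ is very general of degree at least $18$, there is no rational multisection of degree $2$ \cite[Theorem 1.1]{DJR26}. Their theorem leaves open the same problem in each even degree $N\ge 4$.

\subsection{Main results}\label{ssec:main}

We solve this problem for all $N$, and not only for rational surfaces. Denote by $\vol(S)$ the canonical volume of a surface $S$; it is $K^2$ of the minimal model if $S$ is of general type, and $0$ otherwise.

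\begin{theorem}\label{thm:conic}
Let $X\to\PP^2$ be a standard conic bundle whose discriminant is a very general curve of degree $d$. Then $X$ has no rational multisection of degree at most $\sqrt d/21$. More precisely, every multisection $S$ of degree $N\le\sqrt d/21$ is of general type, with
$$\vol(S)>\frac{d}{74N}.$$
\end{theorem}

Ruled, elliptic, abelian, and K3 multisections of low degree are thus excluded as well. Note that every smooth plane curve of degree $d\ge 3$ is the discriminant of a standard conic bundle \cite{AM72}.

Theorem \ref{thm:conic} is deduced from a statement on covers of the plane. Call {\it multiple plane} a surjective morphism $f:S\to\PP^2$ from a smooth connected projective surface. Given a smooth plane curve $D$, say that an irreducible curve of $S$ {\it lies over} $D$ if it is mapped onto $D$, and denote the normalization of the union of these curves by $S_D$.

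\begin{theorem}\label{thm:lefschetz}
Let $D\subset\PP^2$ be a very general curve of degree $d$. For {\bf every} multiple plane $f:S\to\PP^2$ whose degree $N$ and volume satisfy
\begin{equation}\label{eq:hyp}
N\le\frac{\sqrt d}{21}\qquad\text{and}\qquad \vol(S)\le\frac{d}{74N},
\end{equation}
the following hold:

\smallskip
\noindent{\rm (a)} $f$ is unramified along each curve lying over $D$,

\smallskip
\noindent{\rm (b)} the curve $S_D$ is irreducible,

\smallskip
\noindent{\rm (c)} the map $\pi_1(S_D)\to\pi_1(D)$ is surjective.
\end{theorem}

The second condition in \eqref{eq:hyp} is automatic if $S$ is not of general type. The classical theorems of Bertini and Lefschetz require $D$ to be in general position with respect to $f$. Here $f$ may be chosen in terms of $D$, and neither the degree nor the singularities of its branch curve are restricted.

\begin{remark}\label{rk:limits}
(a) Theorem \ref{thm:conic} does not prove Iskovskikh's conjecture, which asks for one $d$ that works for all $N$. Its conclusion is in fact false for large $N$. By Tsen's theorem, the restriction of $X$ to the generic line of a pencil acquires a section after a finite extension of the function field of the pencil, and this section sweeps out a ruled multisection.

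\smallskip
\noindent
(b) Neither condition in \eqref{eq:hyp} can be dropped. Double planes branched along $D$ (and a line, if $d$ is odd) violate (a). If $F(x,y)=0$ is an equation of $D$, then $(x,y)\mapsto(x,y+F(x,y))$ defines a rational multiple plane of degree $d$ which is the identity on $D$, so that (a) or (b) fails. We do not know the optimal range for $N$, and have not optimized the constants. For rational surfaces and $N=2$, the bound $d\ge 18$ from \cite{DJR26} is much better than ours.
\end{remark}

\subsection{Application}\label{ssec:application}

Theorem \ref{thm:lefschetz} applies to Brauer classes of any order.

\begin{corollary}\label{cor:brauer}
Let $D\subset\PP^2$ be a very general curve of degree $d$, and let $S\to\PP^2$ be a multiple plane satisfying \eqref{eq:hyp}. Then the map $\Br(\PP^2\setminus D)\to\Br(\CC(S))$ is injective.
\end{corollary}

Hence Theorem \ref{thm:conic} holds more generally for all Severi--Brauer schemes over $\PP^2\setminus D$ with non-zero Brauer class. Corollary \ref{cor:brauer} and Theorem \ref{thm:conic} are derived in \S\ref{sssec:residues}.

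\subsection{Methods and organization of the paper}

As in \cite{DJR26}, we use the generality of $D$ only through Chen's algebraic hyperbolicity theorem \cite{Che04}: a curve whose genus is small compared to its degree meets $D$ transversally at most of their common points. The idea of applying this to the branch curve, whose genus is controlled by the birational type of $S$, is due to \cite{DJR26}. For $N=2$, one transversal point at a smooth point of the branch curve gives the conclusion. For larger $N$, it does not, since the local monodromy at such points could preserve a partition of the sheets.

To rule this out, we work on a well-chosen component $W$ of $S\times_{\PP^2}S$. The ramification divisor $R$ of $f$ is nef, and $R^2$ is only linear in the degree of $R$. We deduce that $W$ contains a curve $\rho$, along which two sheets come together, whose class is close to a multiple of the pullback of $R$. By the Hodge index theorem, a curve over $D$ that meets the pullback of $R$ often must also meet $\rho$ often. It then meets $\rho$ at a transversal point, where the two sheets get connected by the monodromy of $D$. If $f$ is imprimitive, this may only connect the sheets within the blocks of a block system, and we conclude by induction on $N$. Applying the Hodge index theorem to curves on a fiber product of multiple planes is a technique from Kulikov's work on Chisini's conjecture \cite{Kul99}; its use for Lefschetz type statements goes back to Nori \cite{Nor83}.

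The notation and the results quoted from the literature are gathered in \S\ref{sec:notation}. Theorem \ref{thm:lefschetz} is proved in \S\ref{sec:proof}, except for the construction of $W$ and $\rho$, which occupies \S\ref{sec:rho}.

\section{Notation and prerequisites}\label{sec:notation}

The base field is $\CC$, and $D$ is a smooth plane curve of degree $d$.

\subsection{Basic terminology}

\subsubsection{Multiple planes}\label{sssec:planes}

Let $f:S\to\PP^2$ be a multiple plane of degree $N$. We denote the pullback of the class of a line by $L$, so that $L^2=N$. The {\it ramification divisor} $R$ is the zero divisor of the Jacobian of $f$; it satisfies
$$R\sim K_S+3L.$$
An irreducible curve of $S$ is {\it contracted} if its image is a point; it then has negative self-intersection. The coefficient in $R$ of a non-contracted curve is $e-1$, where $e$ is the ramification index of $f$ along it.

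By the classification of surfaces, $K_S^2\le\max(9,\vol(S))$. If $S$ rationally dominates a surface $S_1$, then $\vol(S_1)\le\vol(S)$, as pluricanonical forms pull back. The hypotheses and the conclusions of Theorem \ref{thm:lefschetz} only depend on the extension $\CC(S)/\CC(\PP^2)$.

\subsubsection{Sheets}\label{sssec:sheets}

Fix a finite Galois extension $M/\CC(\PP^2)$ containing $\CC(S)$, with group $G$. A {\it sheet} of $f$ is a $\CC(\PP^2)$-embedding $\CC(S)\to M$. The sheets form a transitive $G$-set $\Omega$ with $N$ elements.

Fix also a place $\fP$ of $M$ above $D$, with decomposition group $G_\fP$ and inertia group $I$. Its residue field is the function field of a smooth projective curve $Y$, and $Y\to D$ is Galois with group $G_\fP/I$. Let
$$J=\langle\,\sigma\in G_\fP \mid \sigma \text{ has a fixed point on } Y\,\rangle .$$
This is a normal subgroup of $G_\fP$ containing $I$, and $Y/J\to D$ is the largest \'etale subcover of $Y\to D$.

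Reducing a sheet $\omega$ modulo $\fP$ gives a morphism $\phi_\omega:Y\to S$, whose image $D_\omega$ lies over $D$. We use the following standard facts from ramification theory:

\smallskip
\noindent
- $\phi_\omega=\phi_{\omega'}$ if and only if $I\omega=I\omega'$, and $D_\omega=D_{\omega'}$ if and only if $G_\fP\omega=G_\fP\omega'$,

\smallskip
\noindent
- a curve $C$ lying over $D$ is the image of exactly $\deg(C/D)$ distinct morphisms $\phi_\omega$,

\smallskip
\noindent
- the ramification index of $f$ along $D_\omega$ is $|I\omega|$.

\smallskip
\noindent
We call $\omega$ {\it unramified} if it is fixed by $I$. The set $\Omega^I$ of unramified sheets is $G_\fP$-stable.

\begin{lemma}\label{lem:translation}
Conclusions {\rm (a)}, {\rm (b)}, {\rm (c)} of Theorem \ref{thm:lefschetz} all hold for $f$ if and only if $\Omega=\Omega^I$ and $J$ is transitive on $\Omega$.
\end{lemma}

\begin{proof}
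Conclusion (a) means that $\Omega=\Omega^I$. In this case, $\Omega$ is the $\Gal(Y/D)$-set associated with the cover $S_D\to D$, and $J\backslash\Omega$ is the one associated with its largest \'etale subcover. This subcover has degree $1$ exactly when (b) and (c) hold.
\end{proof}

\begin{lemma}\label{lem:meeting}
Assume that $\phi_\omega(y)=\phi_{\omega'}(y)=p$ for some $y\in Y$, and that the divisor $f^*D$ has multiplicity $1$ at $p$. Then $J\omega=J\omega'$.
\end{lemma}

\begin{proof}
Only one component $C$ of $f^*D$ passes through $p$, and it is smooth at $p$. So $\phi_\omega$ and $\phi_{\omega'}$ are $D$-morphisms from $Y$ to the normalization $\widetilde C$ of $C$, and they agree at $y$. As $Y\to D$ is Galois, $\phi_{\omega'}=\phi_\omega\circ\sigma$ for some $\sigma\in\Gal(Y/D)$. The points $y$ and $\sigma(y)$ are in the same fiber of the Galois cover $\phi_\omega:Y\to\widetilde C$. After composing $\sigma$ with a deck transformation of that cover, we have $\sigma(y)=y$. Hence $\phi_{\omega'}=\phi_{\tau\omega}$ for some $\tau\in J$, and $\omega'\in I\tau\omega\subset J\omega$.
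\end{proof}

\subsubsection{Orbitals}\label{sssec:orbitals}

An {\it orbital} is an orbit $\Theta$ of $G$ on the ordered pairs of distinct sheets. Its {\it valency} is the integer $n=|\Theta|/N$. The valencies of all orbitals add up to $N-1$.

Orbitals correspond to the irreducible components of $S\times_{\PP^2}S$ that dominate $\PP^2$ and differ from the diagonal. We denote by $W=W_\Theta$ the minimal resolution of the normalization of the component associated with $\Theta$. The two projections $p_1,p_2:W\to S$ have degree $n$, and $h=f\circ p_1=f\circ p_2$ is a multiple plane of degree $nN$, whose set of sheets is $\Theta$. For $\theta=(\omega,\omega')\in\Theta$, we thus have a morphism $\phi_\theta:Y\to W$, with image $D_\theta$, such that $p_1\circ\phi_\theta=\phi_\omega$ and $p_2\circ\phi_\theta=\phi_{\omega'}$.

Consider the $G_\fP$-stable set
$$\Theta_0=\{(\omega,\omega')\in\Theta \mid J\omega\neq J\omega', \text{ and at least one of } \omega,\omega' \text{ is unramified}\}.$$
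We attach three divisors on $W$ to the orbital $\Theta$:
\begin{equation}\label{eq:divisors}
H=p_1^*L,\qquad A=p_1^*R+p_2^*R,\qquad Z=\bigcup_{\theta\in\Theta_0}D_\theta ,
\end{equation}
where $Z$ is taken reduced. Note that $H^2=nN$.

\subsection{Prerequisites}

\subsubsection{Algebraic hyperbolicity}

The next statement is \cite[Theorem 1.7]{Che04} for the plane; see \cite{PR07} for another proof.

\begin{theorem}[Chen]\label{thm:chen}
Let $D$ be a very general plane curve of degree $d$. If $C\neq D$ is an irreducible plane curve, with normalization $\nu:\widetilde C\to C$, then
$$2g(\widetilde C)-2+|\nu^{-1}(D)|\ge (d-4)\deg C .$$
\end{theorem}

Apart from smoothness, this is the only property of $D$ that we use. Let $\nu:C\to\PP^2$ be any non-constant morphism from a smooth connected projective curve of genus $g$, with $\nu(C)\neq D$, and set $b=\deg\nu^*\mathcal O(1)$. By the Riemann--Hurwitz formula, we still have $2g-2+|\nu^{-1}(D)|\ge(d-4)b$. The multiplicities $m_q=\ord_q(\nu^*D)$, for $q\in\nu^{-1}(D)$, add up to $db$. Therefore
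\begin{equation}\label{eq:tangency}
\sum_{m_q\ge 2}m_q\ \le\ 2\sum_{q\in\nu^{-1}(D)}(m_q-1)\ \le\ 2\,(2g-2+4b).
\end{equation}

\subsubsection{Residues}\label{sssec:residues}

As $D$ is smooth and $\Br(\PP^2)=0$, the residue along $D$ is an injective map
$$\partial_D:\Br(\PP^2\setminus D)\to H^1(D,\QQ/\ZZ)=\Hom(\pi_1(D),\QQ/\ZZ).$$
If $C\subset S$ lies over $D$ with ramification index $e$, the residue of $f^*\alpha$ along $C$ is $e$ times the pullback of $\partial_D\alpha$. See \cite[\S3.7]{CTS21} for both facts. The deduction below is standard; for conic bundles, cf.\ \cite[Proposition 18]{Kol17} and \cite[\S2]{DJR26}.

\begin{proof}[Proof of Corollary \ref{cor:brauer} and Theorem \ref{thm:conic} assuming Theorem \ref{thm:lefschetz}]
Let $\alpha\in\Br(\PP^2\setminus D)$ be non-zero. By (a) and (b), a single curve lies over $D$, and the residue of $f^*\alpha$ along it is the pullback of $\partial_D\alpha$ to $S_D$. This is non-zero by (c), which proves Corollary \ref{cor:brauer}.

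A standard conic bundle with discriminant $D$ defines a class $\alpha\in\Br(\PP^2\setminus D)$. Its residue is the \'etale double cover of $D$ parametrizing the components of the singular fibers. This cover is connected, since the relative Picard number is $1$; so $\alpha\neq0$. If $S$ is a multisection, the generic fiber has a point over $\CC(S)$, and $\alpha$ vanishes in $\Br(\CC(S))$. By Corollary \ref{cor:brauer}, a smooth model of $S$ cannot satisfy \eqref{eq:hyp}.
\end{proof}

\subsubsection{Connectivity of graphs}

We shall also need the following result from \cite{Wat70}.

\begin{theorem}[Watkins]\label{thm:watkins}
Let $\mathcal G$ be a finite connected simple graph whose automorphism group is transitive on the edges. If every vertex has at least $n$ neighbors, then $\mathcal G$ cannot be disconnected by removing fewer than $n$ vertices.
\end{theorem}

\section{Proof of Theorem \ref{thm:lefschetz}}\label{sec:proof}

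From now on, $D$ satisfies the conclusion of Theorem \ref{thm:chen} and $f:S\to\PP^2$ satisfies \eqref{eq:hyp}. The case $N=1$ being trivial, we assume $N\ge2$. After blowing down, we may also assume that $f$ contracts no $(-1)$-curve. Set
$$\kappa=\frac{d}{441N^2}\qquad\text{and}\qquad a=R\cdot L .$$
By \eqref{eq:hyp}, we have $\kappa\ge1$ and $\vol(S)\le 6\kappa N$. The preimage of a general line is smooth and connected, so the Riemann--Hurwitz formula gives $a\ge 2N-2\ge N$. Define the {\it weight} of a sheet $\omega$ by
$$\lambda(\omega)=\frac{R\cdot D_\omega}{a\,\deg(D_\omega/D)}=\frac{\deg\phi_\omega^*\mathcal O(R)}{a\,\deg(Y/D)} .$$
It is constant on the orbits of $G_\fP$.

\subsection{Reduction to Lemmas \ref{lem:R}, \ref{lem:Z}, and \ref{lem:rho}}

The first lemma is the only place where the bound on the volume enters the estimates.

\begin{lemma}\label{lem:R}
{\rm (a)} The divisor $R$ is nef and $R^2\le 6\kappa a$.

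\smallskip
\noindent
{\rm (b)} All weights are non-negative, and $\sum_{\omega\in\Omega^I}\lambda(\omega)\ge d-12\kappa$.
\end{lemma}

The other two concern the divisors $H$, $A$, $Z$ from \eqref{eq:divisors}.

\begin{lemma}\label{lem:Z}
For every orbital, the projection $Z_0=Z-\frac{Z\cdot H}{H^2}H$ of $Z$ onto the orthogonal complement of $H$ satisfies $Z_0^2\ge-A\cdot Z$.
\end{lemma}

\begin{lemma}\label{lem:rho}
There exist an orbital $\Theta$, of valency $n$, and an effective divisor $\rho$ on $W_\Theta$ such that, with $\beta=H\cdot\rho$,

\smallskip
\noindent{\rm (a)} $\beta\ge na/(2N-2)$,

\smallskip
\noindent{\rm (b)} $A\cdot\rho\le 72\kappa\beta$ and $\rho^2\ge-36\kappa\beta$,

\smallskip
\noindent{\rm (c)} $Z\cdot\rho\le 74\kappa\beta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lefschetz} assuming the three lemmas]
We argue by induction on $N$, and suppose that the conclusion fails for $f$. Take $\Theta$ and $\rho$ as in Lemma \ref{lem:rho}. The divisor $A$ is nef and $A\cdot H=2na$. We bound the number
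$$z=\frac{A\cdot Z}{2na}\ge 0$$
from above and from below.

\medskip
\noindent{\it First step: Upper bound.} The class
$$\xi=\frac{A}{2na}-\frac{\rho}{\beta}$$
is orthogonal to $H$. From $A^2\ge0$ and Lemma \ref{lem:rho}(a),(b), we get
$$-\xi^2\le\frac{A\cdot\rho}{na\beta}-\frac{\rho^2}{\beta^2}\le\frac{72\kappa}{na}+\frac{36\kappa}{\beta}\le\frac{72\kappa N}{na}.$$
By Lemma \ref{lem:Z}, we also have $-Z_0^2\le 2naz$. By the Hodge index theorem, the intersection form is negative definite on the numerical classes orthogonal to $H$. Lemma \ref{lem:rho}(c) and the Cauchy--Schwarz inequality then give
$$z-74\kappa\ \le\ Z\cdot\xi\ =\ Z_0\cdot\xi\ \le\ 12\sqrt{\kappa Nz}\ \le\ \frac z2+72\kappa N,$$
that is,
\begin{equation}\label{eq:upper}
z\le(144N+148)\,\kappa .
\end{equation}

\medskip
\noindent{\it Second step: Use of the induction hypothesis.} Let $\mathcal G$ be the graph on $\Omega$ whose edges are the sets $\{\omega,\omega'\}$ with $(\omega,\omega')\in\Theta$. Every vertex has at least $n$ neighbors, and $G$ is transitive on the vertices and on the edges. Call {\it blocks} the connected components of $\mathcal G$. Each of them is an edge-transitive graph with at least two vertices.

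The blocks form a quotient of the $G$-set $\Omega$. They are therefore the sheets of a multiple plane $S_1\to\PP^2$ of degree less than $N$, with $\CC(S_1)\subset\CC(S)$. As $\vol(S_1)\le\vol(S)$, this multiple plane satisfies \eqref{eq:hyp}. By induction and Lemma \ref{lem:translation}, $J$ permutes the blocks transitively.

It follows that no $J$-orbit $O\subset\Omega^I$ contains a block. Indeed, $O$ would otherwise contain all the blocks, so $O=\Omega$, and the conclusion would hold for $f$ by Lemma \ref{lem:translation}.

\medskip
\noindent{\it Third step: Lower bound.} Let $\Sigma$ be the set of unramified sheets $\omega$ that have a neighbor outside $J\omega$. Partition $\Omega^I$ into the non-empty sets $P=O\cap B$, where $O\subset\Omega^I$ is a $J$-orbit and $B$ is a block. By the second step, $P\neq B$. Hence either $P\subset\Sigma$, or removing $P\cap\Sigma$ disconnects $B$, in which case $|P\cap\Sigma|\ge n$ by Theorem \ref{thm:watkins}. In both cases, $|P\cap\Sigma|\ge n|P|/N$. As $\lambda$ is constant and non-negative on $P$, Lemma \ref{lem:R}(b) yields
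\begin{equation}\label{eq:sigma}
\sum_{\omega\in\Sigma}\lambda(\omega)\ge\frac nN\,(d-12\kappa).
\end{equation}

For $\theta=(\omega,\omega')\in\Theta$, computing the degree of $\phi_\theta^*\mathcal O(A)$ shows that
$$A\cdot D_\theta=a\,\deg(D_\theta/D)\,\bigl(\lambda(\omega)+\lambda(\omega')\bigr).$$
The curve $D_\theta$ comes from exactly $\deg(D_\theta/D)$ orbits of $I$ on $\Theta$. Thus
$$A\cdot Z=a\sum_{(\omega,\omega')}\bigl(\lambda(\omega)+\lambda(\omega')\bigr),$$
where $(\omega,\omega')$ ranges over a set of representatives of the $I$-orbits on $\Theta_0$. Every $\omega\in\Sigma$ is a coordinate of some element of $\Theta_0$. Being fixed by $I$, it is a coordinate of one of the representatives. So $A\cdot Z\ge a\sum_{\omega\in\Sigma}\lambda(\omega)$, and \eqref{eq:sigma} gives
\begin{equation}\label{eq:lower}
z\ge\frac{d-12\kappa}{2N}.
\end{equation}

Since $N\ge2$, inequalities \eqref{eq:upper} and \eqref{eq:lower} imply
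$$d\le(288N^2+296N+12)\,\kappa\le 439N^2\kappa .$$
This contradicts $d=441N^2\kappa$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:R}}

(a) As $L$ is nef, it suffices by the cone theorem to check that $R\sim K_S+3L$ is non-negative on every $K_S$-negative extremal ray. Such a ray is spanned by a curve $C$ which is a $(-1)$-curve, a fiber of a ruling, or a line in $S\simeq\PP^2$ \cite[Theorems 1.24 and 1.28]{KM98}. In each case, $K_S\cdot C\ge-3$ and $C$ is not contracted by $f$, whence $R\cdot C\ge0$. Next, $K_S^2\le\max(9,6\kappa N)$ and $N\le a$ give
$$R^2=K_S^2-9N+6a\le 6(\kappa-1)N+6a\le 6\kappa a .$$

(b) The weights are non-negative since $R$ is nef. Write $f^*D=D'+F$, where $D'$ is the sum of the curves lying over $D$ along which $f$ is unramified. We claim that $F\le 2R$. A component of $F$ lying over $D$ has coefficient $e\ge2$ in $F$, and $e-1$ in $R$. Any other component $E$ is contracted to a point of $D$. Take local coordinates $(u,v)$ centered at this point, with $D=\{u=0\}$. The pullback of $du\wedge dv/(uv)$ has at most a simple pole along $E$, so
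$$\ord_E(R)\ge\ord_E(u)+\ord_E(v)-1\ge\ord_E(u)=\ord_E(F).$$
This proves the claim. Using (a), we conclude that
$$a\sum_{\omega\in\Omega^I}\lambda(\omega)=R\cdot D'=da-R\cdot F\ge da-2R^2\ge(d-12\kappa)\,a .$$

\subsection{Proof of Lemma \ref{lem:Z}}

We first bound $K_W\cdot Z$, and then apply the adjunction formula.

The subscheme $T=S\times_{\PP^2}S$ of $S\times S$ is locally defined by two equations. It has dimension $2$, because $f$ has only finitely many fibers of dimension $1$. Hence $T$ is a local complete intersection, with invertible dualizing sheaf
$$\omega_T=\bigl(\omega_S\boxtimes\omega_S\bigr)|_T\otimes\mathcal O_{\PP^2}(3).$$
The pullback of $\omega_T$ to $W$ is $\mathcal O(A-3H)$. Factor $W\to T$ as the minimal resolution $\mu:W\to\overline W$ followed by the finite map $\nu:\overline W\to T$, where $\overline W$ is the normalization of a component of $T$. Over the smooth locus of $T$, which meets this component, $\nu\circ\mu$ is an open immersion and identifies $\omega_W$ with the pullback of $\omega_T$. This identification defines a divisor $\Delta$ on $W$, supported over the singular locus of $T$, such that
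$$K_W+\Delta\sim A-3H .$$

The divisor $\Delta$ is effective. Indeed, duality for finite morphisms \cite[Proposition 5.68]{KM98} gives $\nu_*\omega_{\overline W}=\mathcal{H}om(\nu_*\mathcal O_{\overline W},\omega_T)$. Evaluation at $1$ is a map $\nu_*\omega_{\overline W}\to\omega_T$ which extends the above identification. Local sections of $\omega_{\overline W}$ are therefore regular as sections of $\nu^*\omega_T$, which means that $\mu_*\Delta\ge0$. Moreover, $\Delta\cdot E=-K_W\cdot E\le0$ for every $\mu$-exceptional curve $E$, as $\mu$ is minimal. So $\Delta\ge0$ by the negativity lemma \cite[Lemma 3.39]{KM98}.

Let $\theta=(\omega,\omega')\in\Theta_0$. Then $f$ is \'etale at the generic point of $D_\omega$ or of $D_{\omega'}$. So one of the projections $T\to S$ is \'etale at the image of the generic point of $D_\theta$, and $T$ is smooth there. Hence $Z$ and $\Delta$ have no common component. Denote the degree of $Z$ over $D$ by $k$; we have $k\le nN=H^2$ and $H\cdot Z=kd$. It follows that
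$$K_W\cdot Z\le A\cdot Z-3kd .$$
On the other hand, let $Z_1,\dots,Z_r$ be the components of $Z$ and $\widetilde Z_1,\dots,\widetilde Z_r$ their normalizations. The adjunction and Riemann--Hurwitz formulas give
$$(K_W+Z)\cdot Z\ge\sum_{j=1}^r\bigl(2g(\widetilde Z_j)-2\bigr)\ge k\,d(d-3).$$
Thus $Z^2\ge kd^2-A\cdot Z$, and finally $Z_0^2=Z^2-k^2d^2/H^2\ge-A\cdot Z$.

\section{Proof of Lemma \ref{lem:rho}}\label{sec:rho}

We keep the assumptions of \S\ref{sec:proof}. Let $\Gamma_1,\dots,\Gamma_r$ be the non-contracted components of $R$, and $\Gamma=\Gamma_1+\dots+\Gamma_r$. Denote the ramification index along $\Gamma_i$ by $e_i$ and the geometric genus of $\Gamma_i$ by $g_i$. Set
$$b_i=L\cdot\Gamma_i\qquad\text{and}\qquad c_i=(2R+\Gamma)\cdot\Gamma_i ,$$
so that $a=\sum_i(e_i-1)b_i$. All the intersection numbers in Lemma \ref{lem:rho}(b),(c) will be estimated in terms of the $c_i$.

\begin{lemma}\label{lem:cost}
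{\rm (a)} We have $c_i\ge R\cdot\Gamma_i\ge0$ and $c_i\ge 2g_i-2+3b_i$ for all $i$.

\smallskip
\noindent
{\rm (b)} We have $\sum_i(e_i-1)c_i\le18\kappa a$.
\end{lemma}

\begin{proof}
By adjunction, $c_i-R\cdot\Gamma_i=(K_S+\Gamma+3L)\cdot\Gamma_i\ge2g_i-2+3b_i>0$. As $R$ is nef, (a) follows. Let $R'=\sum_i(e_i-1)\Gamma_i$. The divisor $R-R'$ is effective and has no common component with $\Gamma$. Hence $R\cdot R'\le R^2$ and $\Gamma\cdot R'\le\Gamma\cdot R\le R^2$. The sum in (b) equals $(2R+\Gamma)\cdot R'$, so it is at most $3R^2\le18\kappa a$.
\end{proof}

The next lemma produces the components of $\rho$.

\begin{lemma}\label{lem:lift}
To each pair $(i,\zeta)$, with $1\le i\le r$ and $\zeta\neq1$ an $e_i$-th root of unity, one can attach an orbital $\Theta(i,\zeta)$ and an irreducible curve $\rho_{i,\zeta}$ on $W_{\Theta(i,\zeta)}$ in such a way that:

\smallskip
\noindent{\rm (a)} distinct pairs give distinct curves,

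\smallskip
\noindent{\rm (b)} $p_1$ and $p_2$ coincide on $\rho_{i,\zeta}$ and map it birationally onto $\Gamma_i$,

\smallskip
\noindent{\rm (c)} $\rho_{i,\zeta}^2\ge-c_i$.
\end{lemma}

\begin{proof}
Near a general point of $\Gamma_i$, the map $f$ is a cyclic cover of degree $e_i$. We blow up $S$ until the deck transformations extend along the whole curve, keeping track of the self-intersection, and then take their graphs.

\medskip
\noindent{\it First step: Making $\Gamma$ smooth.} Blow up singular points of $\Gamma$, and then of its strict transforms, until the strict transform is smooth. At each center, the strict transform of $\Gamma$ has some multiplicity $m\ge2$, and that of $\Gamma_i$ some multiplicity $m_i\ge 0$. The number $(2K+\Gamma)\cdot\Gamma_i$, computed with the current canonical class and strict transforms, changes by $(2-m)m_i\le0$. Its initial value is $c_i-6b_i$. The final strict transforms $\widetilde\Gamma_i$ are smooth and disjoint, so its final value is $2(2g_i-2)-\widetilde\Gamma_i^2$. Hence
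\begin{equation}\label{eq:first}
\widetilde\Gamma_i^2\ge2(2g_i-2)+6b_i-c_i .
\end{equation}

\medskip
\noindent{\it Second step: A normal form.} Fix a point of $\PP^2\setminus f(\Gamma)$. Projecting from it gives a morphism $\widetilde\Gamma_i\to\PP^1$ of degree $b_i$. For each point of $\widetilde\Gamma_i$ where this morphism has ramification index $m\ge2$, perform $m$ successive blow-ups, each centered at the point of the strict transform of $\widetilde\Gamma_i$ above the given one. By the Riemann--Hurwitz formula, at most $2(2g_i-2+2b_i)$ blow-ups are made on $\widetilde\Gamma_i$. Denote the resulting multiple plane by $f':S'\to\PP^2$, and the strict transform of $\Gamma_i$ by $\Gamma_i'$. From \eqref{eq:first}, we get
\begin{equation}\label{eq:second}
(\Gamma_i')^2\ge 2b_i-c_i\ge-c_i .
\end{equation}

We claim that, at every point $q\in\Gamma_i'$, there are analytic coordinates $(t,s)$ on $S'$, with $\Gamma_i'=\{s=0\}$, and $(u,v)$ on $\PP^2$, in which $f'$ is given by
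\begin{equation}\label{eq:normalform}
u=t^m,\qquad v=v_0(t)+t^\ell s^{e_i}
\end{equation}
for some integers $m\ge1$, $\ell\ge0$ and some holomorphic function $v_0$.

Choose $(u,v)$ centered at $f'(q)$, with $u$ the pullback of a local coordinate on $\PP^1$ under the projection. Let $m$ be the vanishing order of $u|_{\Gamma_i'}$ at $q$. If $m=1$, take $t=u$. Assume $m\ge2$. Before the $m$ blow-ups, there are coordinates $(t,s_1)$ with $\widetilde\Gamma_i=\{s_1=0\}$ and $u=t^m+s_1\psi(t,s_1)$. After them, we have $s_1=t^ms$, and so $u=t^m(1+s\psi)$. Replacing $t$ by $t(1+s\psi)^{1/m}$, we again obtain $u=t^m$.

The Jacobian of $f'$ is now $mt^{m-1}\,\partial v/\partial s$. It vanishes to order $e_i-1$ along $\Gamma_i'$. As $\Gamma_1',\dots,\Gamma_r'$ are smooth and disjoint, every other branch of its zero set at $q$ is contracted to $f'(q)$, and so lies in $\{u=0\}=\{t=0\}$. Thus $\partial v/\partial s$ is the product of $t^\ell s^{e_i-1}$ by a unit, for some $\ell\ge0$. By integration, $v(t,s)-v(t,0)$ is the product of $t^\ell s^{e_i}$ by a unit. Absorbing an $e_i$-th root of this unit into $s$ gives \eqref{eq:normalform}.

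\medskip
\noindent{\it Third step: Taking graphs.} In the coordinates \eqref{eq:normalform}, the map $(t,s)\mapsto(t,\zeta s)$ preserves $f'$, fixes $\Gamma_i'$ pointwise, and acts by $\zeta$ on its normal bundle. Near the points with $t\neq0$, it is the only map with these properties. These local maps therefore glue to a holomorphic map $\sigma_{i,\zeta}:U_i\to S'$, defined on a connected open neighborhood $U_i$ of $\Gamma_i'$.

The graph of $\sigma_{i,\zeta}$ is a smooth analytic surface, isomorphic to $U_i$ and contained in $T'=(S'\times_{\PP^2}S')_{\rm red}$. As $\dim T'=2$, it is an analytic branch of $T'$ at each of its points. So it lifts to an open subset of a connected component $W'$ of the normalization of $T'$. This component dominates $\PP^2$, and it is not the diagonal since $\zeta\neq1$. Let $\Theta(i,\zeta)$ be the corresponding orbital, and $W=W_{\Theta(i,\zeta)}$.

The smooth locus of $W'$ thus contains a copy of $\Gamma_i'$ with the same normal bundle as in $S'$. Distinct pairs $(i,\zeta)$ give disjoint copies: for different $i$, the curves $\Gamma_i'$ are disjoint, and for a fixed $i$, different $\zeta$ give different branches of $T'$.

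Let $W''$ be the minimal resolution of $W'$. It has a birational morphism onto the normalization of the corresponding component of $S\times_{\PP^2}S$, and this morphism factors through the minimal resolution $W$. Define $\rho_{i,\zeta}$ as the image in $W$ of our copy of $\Gamma_i'$. Property (b) holds by construction. In particular, the copies are not contracted by $W''\to W$, which gives (a). Finally, $W''\to W$ is a sequence of blow-downs of $(-1)$-curves, so $\rho_{i,\zeta}^2\ge(\Gamma_i')^2$, and (c) follows from \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rho}]
Call an index $i$ {\it good} if $c_i\le36\kappa b_i$. By Lemma \ref{lem:cost}, the other indices contribute at most $a/2$ to $a=\sum_i(e_i-1)b_i$. Each $i$ occurs in $e_i-1$ pairs $(i,\zeta)$, so the sum of the $b_i$ over all pairs with $i$ good is at least $a/2$. As the valencies add up to $N-1$, there is an orbital $\Theta$, of valency $n$, such that the set $\mathcal P$ of pairs $(i,\zeta)$ with $i$ good and $\Theta(i,\zeta)=\Theta$ satisfies
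$$\sum_{(i,\zeta)\in\mathcal P}b_i\ge\frac{n}{N-1}\cdot\frac a2 .$$
Set $\rho=\sum_{(i,\zeta)\in\mathcal P}\rho_{i,\zeta}$. The left-hand side above is $\beta=H\cdot\rho$, whence (a).

For $(i,\zeta)\in\mathcal P$, Lemmas \ref{lem:cost}(a) and \ref{lem:lift} give
$$A\cdot\rho_{i,\zeta}=2\,R\cdot\Gamma_i\le72\kappa b_i\qquad\text{and}\qquad\rho_{i,\zeta}^2\ge-36\kappa b_i .$$
Distinct irreducible curves have non-negative intersection, so (b) follows by summation.

It remains to prove (c). Let $(i,\zeta)\in\mathcal P$. First, $\Gamma_i$ does not lie over $D$. Otherwise, the Riemann--Hurwitz formula would give $2g_i-2\ge(d-3)b_i$, and so $c_i\ge db_i>36\kappa b_i$ by Lemma \ref{lem:cost}(a).

Let $C$ be the normalization of $\rho_{i,\zeta}$, which has genus $g_i$. For $q\in C$, let $m_q$ be the multiplicity at $q$ of the pullback of $D$. As $Z\le h^*D$, the contribution of $q$ to $Z\cdot\rho_{i,\zeta}$ is at most $m_q$. Assume that this contribution is non-zero. The image $w\in W$ of $q$ is then of the form $\phi_\theta(y)$, with $\theta=(\omega,\omega')\in\Theta_0$ and $y\in Y$. By Lemma \ref{lem:lift}(b), we have
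$$\phi_\omega(y)=p_1(w)=p_2(w)=\phi_{\omega'}(y).$$
Since $J\omega\neq J\omega'$, Lemma \ref{lem:meeting} shows that $f^*D$ has multiplicity at least $2$ at this point of $S$. Hence $m_q\ge2$. Now \eqref{eq:tangency} and Lemma \ref{lem:cost}(a) give
$$Z\cdot\rho_{i,\zeta}\le\sum_{m_q\ge2}m_q\le2\,(2g_i-2+4b_i)\le2\,(c_i+b_i)\le74\kappa b_i ,$$
and (c) follows by summing over $\mathcal P$.
\end{proof}

\begin{thebibliography}{DJR26}

\bibitem[AM72]{AM72}
M.~Artin and D.~Mumford.
Some elementary examples of unirational varieties which are not rational.
{\it Proc. London Math. Soc. (3)}, 25:75--95, 1972.

\bibitem[Che04]{Che04}
X.~Chen.
On algebraic hyperbolicity of log varieties.
{\it Commun. Contemp. Math.}, 6(4):513--559, 2004.

\bibitem[CTS21]{CTS21}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov.
{\it The Brauer--Grothendieck group}.
Springer, Cham, 2021.

\bibitem[DJR26]{DJR26}
J.~Diller, L.~Ji, and E.~Riedl.
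Nonexistence of degree two rational multisections of conic bundles over the plane.
Preprint, arXiv:2609.00185, 2026.

\bibitem[IP99]{IP99}
V.~A. Iskovskikh and Yu.~G. Prokhorov.
{\it Fano varieties}. Algebraic geometry V, Encyclopaedia Math. Sci. 47.
Springer, Berlin, 1999.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori.
{\it Birational geometry of algebraic varieties}.
Cambridge University Press, Cambridge, 1998.

\bibitem[KM17]{KM17}
J.~Koll\'ar and M.~Mella.
Quadratic families of elliptic curves and unirationality of degree 1 conic bundles.
{\it Amer. J. Math.}, 139(4):915--936, 2017.

\bibitem[Kol17]{Kol17}
J.~Koll\'ar.
Conic bundles that are not birational to numerical Calabi--Yau pairs.
{\it \'Epijournal G\'eom. Alg\'ebrique}, 1, 2017.

\bibitem[Kul99]{Kul99}
Vik.~S. Kulikov.
On Chisini's conjecture.
{\it Izv. Math.}, 63(6):1139--1170, 1999.

\bibitem[Nor83]{Nor83}
M.~V. Nori.
Zariski's conjecture and related problems.
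{\it Ann. Sci. \'Ecole Norm. Sup. (4)}, 16(2):305--344, 1983.

\bibitem[PR07]{PR07}
G.~Pacienza and E.~Rousseau.
On the logarithmic Kobayashi conjecture.
{\it J. Reine Angew. Math.}, 611:221--235, 2007.

\bibitem[Wat70]{Wat70}
M.~E. Watkins.
Connectivity of transitive graphs.
{\it J. Combinatorial Theory}, 8:23--29, 1970.

\end{thebibliography}

\end{document}
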